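\documentclass[aps,pre,onecolumn]{revtex4-1}
\usepackage{amsmath,amssymb}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\HH}{\mathbb H}
\newcommand{\FF}{\mathcal F}
\newcommand{\law}{\stackrel{\rm law}{=}}

\begin{document}
\title{Proof of the isostatic plateau and of the low-frequency laws of the sparse random block Laplacian in finite dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the low-frequency spectrum of the Laplacian random block matrix, the Hessian of a random spring network of average connectivity $Z$, in every fixed dimension $d\ge2$. The degree distribution is subject to a counting condition, which holds for regular graphs with $Z\ge 2d$.

When all degrees are at least $d+2$, we prove Parisi's conjecture that at $Z=2d$ the density of states $D(\omega)$ has a finite positive limit $D_0$ at zero frequency. Near this point it has the Marchenko-Pastur form $D_0\sqrt{1-\omega_*^2/\omega^2}$, with $\omega_*=|Z-2d|/(2\pi dD_0)$, and the spectrum on the plateau is purely absolutely continuous. For $Z>2d$ the fraction of modes below $\omega$ is of order $\omega^{k_0-d+1}$, where $k_0$ is the minimum degree.

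Vertices of degree $d+1$ replace the plateau by a power-law divergence, whose exponent we compute exactly.
\end{abstract}

\maketitle

\section{Introduction}

By Maxwell's count, a network of springs in $d$ dimensions needs average connectivity $Z\ge2d$ to be rigid. Simulations of jammed spheres show that at the isostatic point $Z=2d$ the density of vibrational states $D(\omega)$ has a plateau reaching zero frequency, and that above this point the plateau ends at a frequency $\omega_*\propto Z-2d$ \cite{OHern,WNW}. The accepted explanations rest on variational arguments with assumptions on the soft modes \cite{WNW,Yan}, or on effective medium theory \cite{Wyart}.

The Laplacian block matrix is the mean-field model of this transition \cite{Parisi,CKMZ,BPPS}. Its graph is random and its springs have independent random directions. Pernici and Cicuta \cite{PC} proved that its spectral distribution tends to the Marchenko-Pastur law when $d\to\infty$ with $Z/d$ fixed; see \cite{CP,Pernici} for extensions. Convergence of moments does not control the limit $\omega\to0$ at any finite $d$.

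In finite dimension even the expected answer was unsettled. Parisi \cite{Parisi} conjectured a flat $D(\omega)$ with extended modes at $Z=2d$, and a gap or quasi-gap otherwise. Later numerical work in $d=3$ \cite{BPPS,Pernici} found instead a peak at $\omega=0$. It was compatible with a logarithmic divergence on $6$-regular graphs, and with a power divergence when degree $4$ is allowed. On $7$-regular graphs it found $D(\omega)\sim\omega^4$.

We settle these questions for all $d\ge2$. On $2d$-regular graphs the plateau is finite and its modes are extended, and the Marchenko-Pastur edge is the exact scaling limit of the transition (Theorem 1). The exponent $4$ is the value of $k_0-d$ for $k_0=7$, $d=3$ (Theorem 2). With vertices of degree $d+1$ the divergence is real, and its exponent varies continuously with their density (Theorem 3).

Sect.~II defines the ensemble and states the theorems. Sect.~III gives the cavity equations and the basic estimates, and Sects.~IV, V and VI prove the three theorems. Appendix A checks our hypothesis for the ensembles of \cite{Parisi,BPPS}. Appendix B shows that one side of the Marchenko-Pastur equation survives, as an inequality, on every graph of bounded degree.

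We recall the closest rigorous work. For spring networks it concerns static quantities, such as the zero modes \cite{Peled} and the mean elastic moduli \cite{Zaccone}. For scalar operators on trees, absolutely continuous spectrum was obtained close to a deterministic operator in \cite{Klein,ASW,FHS,AB}. The averaged spectral measure of Galton-Watson trees is studied at zero energy in \cite{CS} and at almost every energy in \cite{BCS}. In our model the disorder is never weak, and the limiting cavity field is itself random. We take from \cite{FHS} the use of moments of a hyperbolic distance, and from \cite{ASW} the idea of classifying the limit points of the cavity equation.

Notation. Averages are written $\langle\cdot\rangle$, and $\HH=\{\re z>0\}$. The positive constants $c,C$ may change from line to line, and $f\asymp g$ means $cg\le f\le Cg$. We write $z^\pm=\max(\pm z,0)$.

\section{The ensemble and its low-frequency regimes}

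Fix $d\ge2$. Each edge $e=(i,j)$ carries an independent uniform unit vector $a_e\in\mathbb R^d$ and the projector $X_e=a_ea_e^T$. The Laplacian is $L=\mathcal C^*\mathcal C$, where $(\mathcal C\phi)_e=a_e\cdot(\phi_i-\phi_j)$. Its blocks are $L_{ij}=-X_e$ and $L_{ii}=\sum_{e\ni i}X_e$.

A vertex with at most $d$ springs cannot sustain a stress. As in \cite{Parisi,BPPS}, we therefore replace the Poisson degrees of \cite{CKMZ,PC} by a degree law $p=(p_k)$ supported on $k\ge d+1$. Put
\[
Z=\sum_kkp_k,\qquad \delta=Z-2d .
\]
All laws are assumed to satisfy $\sum_kp_ke^{k/K}\le K$ for one arbitrary fixed $K$. Neighborhoods are taken in this class, on which all moments are continuous.

As the number $N$ of vertices grows, the random graph with degree law $p$ converges locally to a Galton-Watson tree. Its root $o$ has $k$ children with probability $p_k$. Every other vertex has $n$ children, where $P(n=k-1)=kp_k/Z$. The vertices of degree above a large constant form finite clusters. Hence the symmetric operator with off-diagonal blocks $\mathcal C,\mathcal C^*$ is a bounded perturbation of a direct sum of finite matrices, and it is essentially self-adjoint on finitely supported vectors. Resolvent entries are then continuous under local convergence, as in \cite{BL}, and the limiting fraction of modes with frequency at most $\omega$ is
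\[
\Phi(\omega)=\frac1d\big\langle\tr\,[{\bf 1}_{[0,\omega^2]}(L)]_{oo}\big\rangle,\qquad D(\omega)=\Phi'(\omega).
\]
From now on $L$ is the operator on the tree.

We use a strict form of Maxwell's condition:
\begin{equation}
\Big\langle\big(d-{\rm Bin}(k,1-t)\big)^+\Big\rangle<\frac Z2\,t^2\qquad\text{for }0<t<1,
\tag{M}\label{M}
\end{equation}
where $k$ has law $p$ and ${\rm Bin}$ is a binomial variable. Its role is to prevent a separation into a rigid and a floppy part; a similar expression governs the rank of sparse graphs \cite{BLS}. It holds for all regular graphs with $Z\ge2d$ and for all the isostatic and hyperstatic ensembles of \cite{BPPS} (Appendix A).

\subsection{The isostatic point}

\textsl{Theorem 1}. Consider degree laws supported on $k\ge d+2$. Let $p^0$ have mean $2d$ and satisfy (\ref{M}). There is a constant $0<D_0<\infty$, depending on $d$ and $p^0$, such that the following holds with
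\[
\omega_*=\frac{|Z-2d|}{2\pi d\,D_0}.
\]
(a) For every $\varepsilon>0$ there are $\omega_0>0$ and a neighborhood of $p^0$ such that, for $p$ in it, the spectrum of $L$ at frequencies $(1+\varepsilon)\omega_*<\omega<\omega_0$ is almost surely purely absolutely continuous, and for almost all these $\omega$
\begin{equation}
\Big|D(\omega)-D_0\sqrt{1-\omega_*^2/\omega^2}\Big|\le\varepsilon .
\label{main}
\end{equation}
(b) If $p\to p^0$ with $\delta\ne0$ of fixed sign, then for every $u>0$
\[
\frac{\Phi(u\omega_*)}{D_0\,\omega_*}\longrightarrow\pi\,{\bf 1}_{\delta<0}+\int_0^u\sqrt{(1-v^{-2})^+}\,dv .
\]

In particular, on the random $2d$-regular graph $D(\omega)\to D_0$ as $\omega\to0$, and there is no logarithmic divergence. The constant $D_0$ is given in Eq.~(\ref{m0}).

\subsection{The hyperstatic phase}

\textsl{Theorem 2}. Let $p$ satisfy (\ref{M}), with $Z>2d$ and minimum degree $k_0\ge d+2$. Then
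\[
\Phi(\omega)\asymp\omega^{k_0-d+1},\qquad0<\omega\le1 .
\]

For the $7$-regular graph in $d=3$ this is the integrated form of the $\omega^4$ law found in \cite{BPPS}.

\subsection{Vertices of degree $d+1$}

In sphere packings such particles are called bucklers \cite{CCPZ}. Let $\theta=d(d+1)p_{d+1}/Z$, and let $U$ be one coordinate of a uniform unit vector. The function
\[
\chi(s)=\langle|U|^{2s}\rangle\langle|U|^{-2s}\rangle=\frac{\Gamma(d/2)^2}{\cos(\pi s)\,\Gamma(d/2+s)\,\Gamma(d/2-s)}
\]
increases from $1$ to $\infty$ on $[0,\frac12)$. For $0<\theta<1$ define $s=s(p)\in(0,\frac12)$ by $\theta\chi(s)=1$.

\textsl{Theorem 3}. Let $p^0$ satisfy (\ref{M}) and $0<\theta<1$. Uniformly for $0<\omega\le1$ and for $p$ near $p^0$ with $\delta\ge0$,
\begin{equation}
\Phi(\omega)\asymp\Psi(\omega):=\left(\frac{\omega^2}{\delta+\omega^{4s/(1+2s)}}\right)^{2s}.
\label{buck}
\end{equation}

Thus $\Phi(\omega)\asymp\omega^{4s/(1+2s)}\gg\omega$ at $Z=2d$, and $\Phi(\omega)\asymp\omega^{4s}$ at fixed $Z>2d$. The crossover frequency is $\delta^{(1+2s)/(4s)}$, which is no longer linear in $\delta$. For $d=3$ one has $2s=\sqrt{1-\theta}$. For the isostatic ensemble of \cite{BPPS} with degrees $4+{\rm Poisson}(2)$, the exponent of $\Phi$ is $0.921\ldots$

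\section{The cavity equations}

For $\eta\in\HH$ define
\[
g=\eta\,[(\eta^2+L)^{-1}]_{oo},\qquad m(\eta)=\frac1d\langle\tr g\rangle=\int\frac{\eta\,d\Phi(\omega)}{\eta^2+\omega^2}.
\]
Remove an edge with vector $a$, and let $g^{\rm cav}$ be the analogue of $g$ at one of its ends. Put $y=a^Tg^{\rm cav}a$ and $x=1/(\eta+y)$. Since $\re y>0$ and $|y|\le1/\re\eta$, the variable $x$ lies in a compact subset of $\HH$, locally uniformly in $\eta$. Its law is continuous in $(p,\eta)$. By rotational invariance $x$ is independent of $a$. Schur's formula gives the equations of \cite{Parisi},
\begin{equation}
g=\Big(\eta+\sum_{j=1}^kx_jX_j\Big)^{-1},\qquad
\frac1x\law\eta+a^T\Big(\eta+\sum_{j=1}^nx_jX_j\Big)^{-1}a .
\label{cav}
\end{equation}
Here the inputs $x_j$ are independent copies of $x$, independent of $k$, $n$ and all the vectors.

Let $x_j',y_j'$ be the variables of the $j$th edge of the root, computed on the side of the root. By the definition of the law of $n$,
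\begin{equation}
\Big\langle\sum_{j=1}^kf(x_j,x_j')\Big\rangle=Z\,\langle f(x,x')\rangle ,
\label{sym}
\end{equation}
where $x'$ is an independent copy of $x$. Put $h=1/(\eta+y+y')$. The rank-one formula gives
\[
\ell_j:=x_j\,a_j^Tg\,a_j=y_j'h_j,\qquad \eta\tr g+\sum_j\ell_j=d .
\]
Averaging, and using $(y+y')h=1-\eta h$, we get the sum rule
\begin{equation}
\frac Z2\langle h\rangle-d\,m(\eta)=\frac{\delta}{2\eta}.
\label{sum}
\end{equation}

\textsl{Proposition 1}. Let $a_1,\dots,a_l$ be independent uniform unit vectors, with $l\ge d$, and let $0<\varepsilon_j\le1$. The probability that some unit vector $\phi$ satisfies $|a_j\cdot\phi|\le\varepsilon_j$ for all $j$ is at most $C_l\sum_{|S|=l-d+1}\prod_{j\in S}\varepsilon_j$.

\textsl{Proof of Proposition 1}. Project the vectors $b_j=a_j/\varepsilon_j$ on $\phi^\perp$. Choose a set $I$ of $d-1$ indices whose projections span the largest volume. By Cramer's rule, for $j\notin I$ there are $|t_i|\le1$ such that $b_j-\sum_{i\in I}t_ib_i$ is parallel to $\phi$. Its length is then at most $d$. So $a_j$ is within distance $d\,\varepsilon_j$ of the hyperplane spanned by $(a_i)_{i\in I}$. Given these vectors, the events are independent and have probabilities at most $C\varepsilon_j$. Sum over $I$. $\square$

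We draw two consequences. For at least $d+1$ independent copies $z_j$ of a positive variable $z$, independent of the vectors,
\begin{equation}
P\Big(\lambda_{\min}\big(\textstyle\sum_jz_jX_j\big)\le t\Big)\le C\big\langle\min(1,\sqrt{t/z})\big\rangle^2 .
\label{small}
\end{equation}
Next, let $\sigma=\lambda_{\min}(\sum_{j\le l}X_j)$, and let $\sigma'$ be the same quantity with one specified term omitted. Then $\langle\sigma^{-\gamma}\rangle<\infty$ for $\gamma<(l-d+1)/2$. H\"older's inequality and monotonicity in $l$ give
\begin{equation}
\langle(\sigma\sigma')^{-\gamma}\rangle\le C_\gamma\quad\text{if } l\ge d+1,\ 0<\gamma<\tfrac13,\quad\text{or}\quad l\ge d+2,\ 0<\gamma<\tfrac35 .
\label{sig}
\end{equation}
We will also use the following fact about an integrable $W\ge0$:
\begin{equation}
\langle W\rangle\le A\langle\sqrt W\rangle^2\ \text{ and }\ P(W>R)\le\frac1{4A}\quad\Longrightarrow\quad\langle W\rangle\le4AR .
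\label{RH}
\end{equation}
It follows from $\langle\sqrt W\rangle\le\sqrt R+\sqrt{\langle W\rangle P(W>R)}$.

Measure the distance of $x$ from the center of $\HH$ by
\[
\rho(x)=\frac{1+|x|^2}{\re x}=\rho(1/x),
\]
and fix $r=4/7$. The next estimate expresses the fact that a single bad input cannot spoil the output of Eq.~(\ref{cav}).

\textsl{Proposition 2}. Let all degrees be at least $d+2$. Let $\eta\in\HH$ and $\Lambda>0$ satisfy $|\Lambda\eta|\le2$ and $|\eta/\Lambda|\le2$. With $\rho=\rho(x/\Lambda)$,
\[
\langle\rho^r\rangle\le C\langle\rho^{r/2}\rangle^2,\qquad
\langle\|\Lambda g\|^{2r}\rangle+\langle|h/\Lambda|^{2r}\rangle\le C\langle\rho^r\rangle^2 ,
\]
where $C$ depends only on $d$ and $K$.

\textsl{Proof of Proposition 2}. Write $x,y,g,h$ for $x/\Lambda,\Lambda y,\Lambda g,h/\Lambda$. In the recursion the outer $\eta$ becomes $\eta_1=\Lambda\eta$ and the inner one becomes $\eta_2=\eta/\Lambda$. Condition on $n$ and the inputs. Let $\rho_{(1)}\ge\rho_{(2)}$ be the two largest values of $\rho(x_j)$, the first attained at $j=i$.

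Put $\psi=(\eta_2+\sum x_jX_j)^{-1}a$ and $e_j=a_j^T\psi$. Then
\[
a=\eta_2\psi+\sum_jx_je_ja_j,\qquad \bar y=\eta_2|\psi|^2+\sum_jx_j|e_j|^2,\qquad|y|\le|\psi| .
\]
Let $E=\sum_j(1+|x_j|^2)|e_j|^2$, and let $E'$ and $\sigma'$ omit the term $i$. The second relation gives $E\le\rho_{(1)}\re y$ and $E'\le\rho_{(2)}\re y$. Also $|\psi|^2\le\min(E/\sigma,E'/\sigma')$. The first relation and its projection on $a_i^\perp$ give
\[
1\le2|\psi|+\sqrt{nE},\qquad\sin\vartheta\le2|\psi|+\sqrt{nE'},
\]
where $\vartheta$ is the angle between $a$ and $a_i$. Therefore
\[
\rho(\eta_1+y)\le C\rho(y)\le Cn^2\min\Big(\frac{\rho_{(1)}}\sigma,\frac{\rho_{(2)}}{\sigma'\sin^2\vartheta}\Big)
\le\frac{Cn^2}{\sin\vartheta}\sqrt{\frac{\rho_{(1)}\rho_{(2)}}{\sigma\sigma'}} .
\]
The angle is independent of the $a_j$, and $\langle\sin^{-r}\vartheta\rangle<\infty$. Raise the inequality to the power $r$, bound the largest pair by the sum over pairs, and use Eq.~(\ref{sig}) with $\gamma=2/7$. This proves the first claim.

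At the root, $\|g\|\le1/\lambda_{\min}(\sum\re x_j\,X_j)\le\sqrt{\rho_{(1)}\rho_{(2)}/(\sigma\sigma')}$, and Eq.~(\ref{sig}) applies with $\gamma=4/7$. Finally $|h|\le2/\re(1/x+1/x')\le\sqrt{\rho(x)\rho(x')}$. $\square$

For real $0<\eta\le1$ we have $\eta/2\le x\le1/\eta$. In this case $\Lambda$ will denote a median of $x$.

\textsl{Proposition 3}. Let $p^0$ satisfy (\ref{M}). For every $\varepsilon>0$ there are $R$ and a neighborhood of $p^0$ on which $P(R^{-1}\le x/\Lambda\le R)\ge1-\varepsilon$ for all $0<\eta\le1$. Moreover $\langle h\rangle\asymp\Lambda$, uniformly for these $\eta$ and for $p$ near $p^0$. If in addition all degrees are at least $d+2$ and $\delta\ge0$, then
\begin{equation}
\langle\rho(x/\Lambda)^r\rangle\le C,\qquad\Lambda\asymp1+\delta/\eta .
\label{real}
\end{equation}

\textsl{Proof of Proposition 3}. Suppose the first claim fails. Along a sequence with $p\to p^0$, the law of $x/\Lambda$ then converges on $[0,\infty]$ to a law with an atom at $0$ or $\infty$, of mass at most $1/2$. So there are thresholds with $\tau'/\tau\to\infty$ such that $P(x\le\tau)\to t\in(0,1)$ and $P(x\ge\tau')\to1-t$. Since $\tau'\le1/\eta$, we have $\eta\tau\to0$.

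At the root let $M_0=\sum_{x_j\le\tau}x_jX_j\le k\tau$ and $A=g^{-1}-M_0$. Then
\[
\sum_{x_j\le\tau}\ell_j=d-\tr A(A+M_0)^{-1}\le\tr\Big(1+\frac A{k\tau}\Big)^{-1}
\le\tr\Big(1+\frac{\tau'}{k\tau}\sum_{x_j\ge\tau'}X_j\Big)^{-1}.
\]
The vectors are in general position, so the average of the last term tends to the left side of (\ref{M}). By Eq.~(\ref{sym}) and $h\le x$, the average of the first term is at least
\[
Z\langle y'h\,{\bf 1}_{x,x'\le\tau}\rangle=\frac Z2\langle(1-\eta h){\bf 1}_{x,x'\le\tau}\rangle\longrightarrow\frac Z2t^2 .
\]
This contradicts (\ref{M}).

Next, the output of Eq.~(\ref{cav}) satisfies
\begin{equation}
x\le\frac1y=\min_{a\cdot\phi=1}\Big\{\eta|\phi|^2+\sum_jx_j(a_j\cdot\phi)^2\Big\}.
\label{var}
\end{equation}
Let $x_{(1)}=x_i$ and $x_{(2)}$ be the two largest inputs. Try $\phi=a$, and then $\phi$ parallel to the projection of $a$ on $a_i^\perp$. The geometric mean of the two bounds is $x\le(n+2)\sqrt{x_{(1)}x_{(2)}}/\sin\vartheta$. Hence $\langle x^{1/2}\rangle\le C\langle x^{1/4}\rangle^2$, and Eq.~(\ref{RH}) gives $\langle x^{1/2}\rangle\le C\Lambda^{1/2}$. Since $\frac12\min(x,x')\le h\le\sqrt{xx'}$, we obtain $\langle h\rangle\asymp\Lambda$.

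If all degrees are at least $d+2$, Proposition 2 and Eq.~(\ref{RH}) bound $\langle\rho^r\rangle$ and give $m\le C/\Lambda$. Also $m\ge c/\Lambda$, because $\tr g\ge1/(\eta+\sum x_j)$. Then Eq.~(\ref{sum}) reads $\Lambda\asymp1/\Lambda+\delta/\eta$, which gives Eq.~(\ref{real}). $\square$

\section{The limit $Z\to2d$, with $d$ fixed}

In this section $p^0$ is as in Theorem 1, and all degrees are at least $d+2$. At $\eta=0$ the recursion becomes homogeneous,
\begin{equation}
\frac1x\law a^T\Big(\sum_{j=1}^nx_jX_j\Big)^{-1}a ,
\label{hom}
\end{equation}
with $n$ drawn according to $p^0$. This equation was written down in \cite{Parisi}.

The proof has three steps. Proposition 4 shows that the solutions of Eq.~(\ref{hom}) are the complex multiples of one positive random variable. Proposition 5 uses the sum rule to select the multiple, uniformly up to the spectrum. Theorem 1 then follows by Stieltjes inversion.

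\textsl{Proposition 4}. Eq.~(\ref{hom}) has a positive solution $w$ with $\langle\rho(w)^r\rangle<\infty$. Every $\HH$-valued solution with $\langle\rho(x)^r\rangle<\infty$ has the law of $\gamma w$, for a constant $\gamma\in\HH$.

\textsl{Proof of Proposition 4}. By Eq.~(\ref{real}), at $p=p^0$ the moment $\langle\rho(x)^r\rangle$ stays bounded as $\eta\downarrow0$. Any limit point in law is a positive solution $w$.

Given a solution, take $k$ inputs with $k$ of law $p^0$. Let $x_i'$ be the output of Eq.~(\ref{hom}) computed from the inputs $j\ne i$, with $a=a_i$. Then Eq.~(\ref{sym}) holds. Put $M=\sum_{j\le k}x_jX_j$ and $T_{ij}=a_i^TM^{-1}a_j=T_{ji}$, so that $T_{ii}=1/(x_i+x_i')$. Almost surely all $T_{ij}\ne0$. Indeed $T_{ij}\det M$ is a polynomial in the vectors, and it is nonzero for a spanning family with $a_i=a_j$.

\textit{The phase is constant.} With $\psi=M^{-1}a_i$ we have $\bar T_{ii}=\psi^*M\psi=\sum_jx_j|T_{ij}|^2$. Subtracting the term $j=i$,
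\begin{equation}
|T_{ii}|^2x_i'=\sum_{j\ne i}|T_{ij}|^2x_j .
\label{ward}
\end{equation}
Apply the triangle inequality, multiply by $\re x_i$ and sum over $i$. Using then the real part of Eq.~(\ref{ward}),
\[
\sum_i\frac{|x_i'|\re x_i}{|x_i+x_i'|^2}\le\sum_j|x_j|\sum_{i\ne j}|T_{ij}|^2\re x_i=\sum_j\frac{|x_j|\re x_j'}{|x_j+x_j'|^2}.
\]
By Eq.~(\ref{sym}) the two ends have the same average. It is finite, because $|x'|/|x+x'|\le1+\sqrt{\rho(x)\rho(x')}$. So the triangle inequalities are almost surely equalities, and $\arg x_1=\arg x_2$. These are independent variables, hence constant. It remains to compare two positive solutions.

\textit{Positive solutions are proportional.} Let $x,\tilde x$ be positive solutions. Apply the recursion to both with the same $n$ and the same vectors. This is a continuous map of the compact convex set of couplings of their laws into itself. By the Schauder-Tychonoff theorem it has a fixed point. Take the pairs $(x_j,\tilde x_j)$ to be independent with this law, so that Eq.~(\ref{sym}) holds for pairs.

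For fixed vectors and $\xi_j=\log x_j$, the Cauchy-Binet formula gives
\[
\log\det M=\log\sum_{|I|=d}\det(a_I)^2\,e^{\sum_{j\in I}\xi_j}.
\]
This is the log-partition function of an exponential family supported on all $d$-subsets. Its gradient is $\ell_j=x_j/(x_j+x_j')$. As for any finite exponential family, $\xi\mapsto\ell$ is a diffeomorphism from $\mathbb R^k$ modulo constants onto the relative interior of the convex hull of the indicator vectors of the subsets.

The Hessian $\Sigma$ has off-diagonal entries $-x_ix_jT_{ij}^2$, zero row sums, and diagonal part $\Delta={\rm diag}(\ell_j(1-\ell_j))$. Thus
\[
f^T(2\Delta-\Sigma)f=\sum_{i<j}x_ix_jT_{ij}^2(f_i+f_j)^2\ge0 .
\]
This form is positive definite when all $T_{ij}\ne0$, since $k\ge3$.

Join $\xi$ to $\tilde\xi$ by a smooth path on which $\ell$ moves linearly, so that $\Sigma\dot\xi=\tilde\ell-\ell$. Since $\log x_j'=\xi_j-\log\frac{\ell_j}{1-\ell_j}$, the derivative of $\sum_j(\tilde\ell_j-\ell_j)\log(x_jx_j')$ along the path, with the coefficients $\tilde\ell_j-\ell_j$ held fixed, is
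\[
2\dot\xi^T\Sigma\dot\xi-\dot\xi^T\Sigma\Delta^{-1}\Sigma\dot\xi\ge0 .
\]
It is strictly positive at the starting point unless $\tilde\ell=\ell$. Hence, almost surely,
\begin{equation}
\sum_j(\tilde\ell_j-\ell_j)\log\frac{\tilde x_j\tilde x_j'}{x_jx_j'}\ge0,
\label{mono}
\end{equation}
with equality only if $\tilde x_j/x_j$ does not depend on $j$.

Each term of Eq.~(\ref{mono}) is integrable, and it changes sign when primed and unprimed variables are exchanged. By Eq.~(\ref{sym}) the sum has average zero, so it vanishes. The independent variables $\tilde x_1/x_1$ and $\tilde x_2/x_2$ are therefore equal, hence constant. $\square$

\textsl{Remark}. Eq.~(\ref{mono}) expresses the concavity of a Bethe entropy. It is the analogue for determinants of Vontobel's theorem for permanents \cite{Vontobel}.

Choose the scale of $w$ so that the two averages
\begin{equation}
m_0:=\Big\langle\frac{ww'}{w+w'}\Big\rangle=\frac1d\Big\langle\tr\Big(\sum_{j=1}^kw_jX_j\Big)^{-1}\Big\rangle
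\quad\text{coincide, and put}\quad D_0=\frac{2m_0}\pi .
\label{m0}
\end{equation}
Both are finite by the bounds in the proof of Proposition 2. Let
\[
\zeta=\frac{\delta}{4d\,\eta},\qquad\Omega=\mathbb C\setminus\{it:t\in\mathbb R,\ |t|\ge m_0\},\qquad\mathfrak m(\zeta)=\sqrt{m_0^2+\zeta^2}-\zeta .
\]
For $\zeta\in\Omega$, the principal branch $\mathfrak m(\zeta)$ is the only root in $\HH$ of
\begin{equation}
\mathfrak m^2+2\zeta\,\mathfrak m=m_0^2 .
\label{MP}
\end{equation}

\textsl{Proposition 5}. Let $p\to p^0$ and $\eta\to0$ in $\HH$, with $\zeta$ in a compact set $\mathcal K\subset\Omega$. Then $\langle\|g\|^{2r}\rangle$ stays bounded and $m(\eta)-\mathfrak m(\zeta)\to0$, uniformly.

\textsl{Proof of Proposition 5}. We may take $\mathcal K$ star-shaped about $0$. Call a sequence $(p,\eta)$ admissible if it is as in the statement. Let $\beta(p,\eta)=\langle\rho(x)^{r/2}\rangle$, which is a continuous function.

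Suppose first that $\beta$ is bounded along an admissible sequence. By Proposition 2 with $\Lambda=1$, the moment $\langle\rho(x)^r\rangle$ is bounded, and $g$ and $h$ are bounded in $L^{8/7}$. Along a subsequence $\zeta$ converges, and $x$ converges in law to a solution of Eq.~(\ref{hom}). By Proposition 4 this solution is $\gamma w$. Uniform integrability gives $\langle h\rangle\to\gamma m_0$ and $m\to m_0/\gamma$. The sum rule (\ref{sum}) becomes Eq.~(\ref{MP}) for $m_0/\gamma$, so $\gamma=m_0/\mathfrak m(\zeta)$. Thus the claims hold along the sequence, and
\begin{equation}
\limsup\beta\le\beta_*:=\max_{\zeta\in\mathcal K}\big\langle\rho\big(m_0w/\mathfrak m(\zeta)\big)^{r/2}\big\rangle<\infty .
\label{boot}
\end{equation}

Now suppose that $\beta>\beta_*+1$ along an admissible sequence. Join each of its points $(p,\eta)$ to $(p^0,\eta)$ by a segment, and then to $(p^0,|\eta|)$ by a circular arc. On this path $\zeta$ moves radially to $0$ and stays there. At the endpoints $\beta$ is bounded by Eq.~(\ref{real}), so it is eventually less than $\beta_*+1$ by Eq.~(\ref{boot}). Each path then contains a point with $\beta=\beta_*+1$. These points form an admissible sequence which contradicts Eq.~(\ref{boot}). $\square$

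\textsl{Proof of Theorem 1}. Note that $\omega_*=|\delta|/(4dm_0)$. If $\eta=t+i\omega$ with $t>0$ and $\omega>(1+\varepsilon)\omega_*$, then $|\zeta|\le m_0/(1+\varepsilon)$. So Proposition 5 applies uniformly as $t\downarrow0$ on the interval $I=((1+\varepsilon)\omega_*,\omega_0)$. By Fatou's lemma, almost surely
\[
\liminf_{t\downarrow0}\int_I\|g(t+i\omega)\|^{8/7}\,d\omega<\infty .
\]
Up to a constant, $\re\tr g$ is the Poisson integral of the spectral measure at the root, symmetrized in $\omega$. A measure whose Poisson integrals are bounded in $L^q(I)$ along a sequence $t\downarrow0$, with $q>1$, is absolutely continuous on $I$ \cite{Simon,Klein}. The tree is unimodular, so an almost sure property of the root holds at all vertices \cite{AL}. This proves pure absolute continuity.

For almost every $\omega$ we have $D(\omega)=\frac2\pi\re m(0^++i\omega)$. At $\eta=i\omega$ we have $\re\mathfrak m(\zeta)=m_0\sqrt{1-\omega_*^2/\omega^2}$. This gives Eq.~(\ref{main}).

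For (b), take $\eta=t\omega_*$ with fixed $t>0$. Proposition 5 gives
\[
\frac1{\omega_*}\int\frac{d\Phi(u\omega_*)}{t^2+u^2}\longrightarrow m_0\,\frac{\sqrt{1+t^2}-\operatorname{sgn}\delta}{t^2}.
\]
Convergence of Stieltjes transforms implies vague convergence on $[0,\infty)$. The limit measure has density $D_0\sqrt{(1-u^{-2})^+}$, and for $\delta<0$ an atom $2m_0=\pi D_0$ at $0$. $\square$

\textsl{Remark}. In our variables, the Marchenko-Pastur equation proved in \cite{PC} for $d=\infty$ reads $m^2+(2\zeta+\eta/2)m=1/2$. Near the transition, a finite dimension changes only the constant on the right side.

\section{The quasi-gap for $Z>2d$}

In this section $p$ is as in Theorem 2. The soft modes come from vertices whose springs nearly lie in a hyperplane, a mechanism noted in \cite{Parisi,BPPS}. For the upper bound we pin a set of vertices of the right density, and show that the rest of the network has no mode below $\omega$.

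For real stiffnesses $v_j$ define
\[
\FF_\omega(v_1,\dots,v_n)=\inf_{\phi\in\mathbb R^d}\Big\{(1-a\cdot\phi)^2+\sum_jv_j(a_j\cdot\phi)^2-\omega^2|\phi|^2\Big\}\in[-\infty,1].
\]
This function is increasing and upper semicontinuous in the $v_j$. If $M=\sum v_jX_j>\omega^2$, it equals $1/(1+a^T(M-\omega^2)^{-1}a)$. By Eqs.~(\ref{cav}) and (\ref{real}), a limit in law of $\eta x$ as $\eta\downarrow0$ is a variable $\kappa\in(0,1]$ with
\[
\kappa\law\FF_0(\kappa_1,\dots,\kappa_n),\qquad\langle\kappa^{-1/2}\rangle<\infty .
\]
Tilting the $a_j$ continuously towards $a^\perp$ keeps them spanning and sends $\FF_0$ to zero. So the support of $\kappa$ is an interval $[0,\bar\kappa]$.

Fix $0<b<1$. On all directed edges of the tree iterate
\begin{equation}
v=\max\big(-b,\FF_\omega(v_1,\dots,v_n)\big),
\label{trunc}
\end{equation}
starting from $v=1$. The iterates decrease to a solution. As in Eq.~(\ref{cav}), the inputs are independent copies of $v$, independent of the vectors.

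\textsl{Proposition 6}. For a suitable $b$ and all small $\omega$, this solution satisfies $P(\FF_\omega(v_1,\dots,v_n)<-b)\le C\omega^{k_0-d+1}$.

\textsl{Proof of Proposition 6}. We first prove, by induction on the iterates, that
\begin{equation}
P(v<t)\le P(\kappa/2<t)+R\omega\qquad\text{for all real }t,
\label{dom}
\end{equation}
where $R$ does not depend on the small parameters $b,\omega$. This is clear for $v=1$. If it holds for the inputs, we can couple each $v_j$ with a $\kappa_j$ so that $v_j<\kappa_j/2$ has probability at most $R\omega$. Call such an input defective.

Let $M=\sum\kappa_jX_j$ and $\kappa=\FF_0(\kappa_1,\dots,\kappa_n)$. By Eq.~(\ref{small}), $M\ge4\omega$ outside an event of probability at most $C_1\omega$. When $M\ge4\omega$ we have $(M/2-\omega^2)^{-1}\le2M^{-1}+\frac12$. Therefore
\[
\FF_\omega(\kappa_1/2,\dots,\kappa_n/2)\ge f(\kappa):=\frac{2\kappa}{4-\kappa}>\frac\kappa2 ,
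\]
and the output satisfies
\[
P(v<t)\le P(f(\kappa)<t)+C_1\omega+P(v<t,\text{ some input is defective}).
\]

Take $R=3C_1$. Since $n-1\ge d$, almost surely $\FF_0(0,\kappa_2/2,\dots,\kappa_n/2)>0$, and $\FF$ is continuous at this point. So there is $t_0>0$ such that, for all small $b$ and $\omega$,
\[
\big\langle n\,{\bf 1}\{\FF_\omega(-b,\kappa_2/2,\dots,\kappa_n/2)<t_0\}\big\rangle\le\tfrac13 .
\]
For $t\le t_0$, exactly one defective input then contributes at most $R\omega/3$, and two or more contribute $O(\omega^2)$. This gives Eq.~(\ref{dom}). For $t_0\le t\le\bar\kappa/2$, the probability $P(\kappa/2<t\le f(\kappa))$ is bounded below by a positive constant, because the support of $\kappa$ is an interval. It absorbs all the terms of order $\omega$. For $t>\bar\kappa/2$ there is nothing to prove. The induction is complete, and Eq.~(\ref{dom}) passes to the limit. It implies
\begin{equation}
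\big\langle\min(1,\sqrt{\tau/v^+})\big\rangle\le C\sqrt\tau\qquad\text{for }\tau\ge\omega^2 .
\label{half}
\end{equation}

Now let $0<t\le1$ and suppose that $\FF_\omega<-t$. Since $t+(1-z)^2\ge tz^2/2$, there is a unit vector $\phi$ with
\[
\frac t2(a\cdot\phi)^2+\sum_jv_j^+(a_j\cdot\phi)^2\le(n+1)\tau,\qquad\tau=\max(\omega^2,v_1^-,\dots,v_n^-).
\]
Take a union bound over the possible values of $\tau$, and use Proposition 1 with Eq.~(\ref{half}). For $\tau=\omega^2$, apply them to $a$ and $k_0-1$ inputs. For $\tau=v_j^-\ge\omega^2$, condition on $v_j$ and apply them to $a$ and $d$ other inputs. The constants are polynomial in $n$, so
\[
P(\FF_\omega<-t)\le C_2\,t^{-1/2}\big(\omega^{k_0-d+1}+\langle v^-\rangle\big),
\]
with $C_2$ independent of $b$. The integral of the left side over $0<t<b$ is $\langle v^-\rangle$. If $4C_2\sqrt b\le1$, we get $\langle v^-\rangle\le\omega^{k_0-d+1}$. Now take $t=b$. $\square$

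\textsl{Proof of Theorem 2}. Suppose the root has degree $k_0$, and let $\phi$ be a unit normal to $a_1,\dots,a_{d-1}$. With probability at least $c\,\omega^{k_0-d+1}$ we have $\phi^TL_{oo}\phi\le\omega^2/2$. By Markov's inequality, the spectral measure of $\phi$ then gives mass at least $1/2$ to $[0,\omega^2]$. This proves the lower bound.

For the upper bound, pin a vertex if its degree exceeds $1/\omega$, or if $\FF_\omega<-b$ in one of the equations (\ref{trunc}) evaluated at it. By Proposition 6 the root is pinned with probability at most $C\omega^{k_0-d+1}$.

Let $\phi$ be finitely supported and zero at the pinned vertices. Root the tree at a vertex where $\phi=0$. For an edge $e$ from a vertex $j$ to its parent $i$, let $\mathcal E_e$ be the part of $\|\mathcal C\phi\|^2-\omega^2\|\phi\|^2$ coming from $e$ and the subtree of $j$. We claim that $\mathcal E_e\ge v_e(a_e\cdot\phi_i)^2$. This holds far from the root, and we proceed inwards. If $\phi_j=0$, the edges below $j$ contribute nonnegatively, and the claim follows from $v_e\le1$. Otherwise $j$ is not pinned, so $v_e=\FF_\omega$, and the claim follows from the definition of $\FF_\omega$ by homogeneity. Summing at the root gives
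\[
\|\mathcal C\phi\|^2\ge\omega^2\|\phi\|^2 .
\]
Unpinned vertices have bounded degree, so this extends to all square-summable $\phi$ which vanish at the pinned vertices.

Restriction to the pinned vertices is therefore injective on the range of ${\bf 1}_{[0,\omega^2)}(L)$. On a unimodular network, $A\mapsto\langle\tr A_{oo}\rangle/d$ is a finite trace on the von Neumann algebra of covariant operators \cite{AL}. An injective covariant map cannot lower the corresponding dimension (compare \cite{BSV}). Hence $\Phi(\omega^-)\le P(o\text{ is pinned})\le C\omega^{k_0-d+1}$, where $\Phi(\omega^-)$ is the left limit. $\square$

\section{Networks with vertices of degree $d+1$}

In this section $p$ is near the law $p^0$ of Theorem 3, and $0<\eta\le1$. All constants are uniform. Put
\[
\hat\eta=\eta/\Lambda\le2,\qquad F(t)=P(x/\Lambda\le t).
\]
At a vertex of degree $d+1$, Eq.~(\ref{hom}) is linear in the $1/x_j$. Linear branching recursions are known to produce power tails \cite{JO}. We need such a tail down to the cutoff $\hat\eta$.

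\textsl{Proposition 7}. One has $F(t)\le Ct^s$ for all $t>0$, and $F(R\hat\eta)\ge c\,\hat\eta^s$ for a suitable constant $R$.

\textsl{Proof of the first part of Proposition 7}. Let $U,V$ be independent copies of a coordinate of a uniform unit vector. Since $\theta\chi(s)=1$, the weight $\theta|U/V|^{2s}$ defines a probability law $\tilde P$, with expectation $\tilde E$. Let $(U_i,V_i)$ be independent with this law, and put $S_l=\sum_{i\le l}\log(U_i/V_i)^2$. Then $\tilde Ee^{-sS_l}=\theta^l$, so $S_l\to\infty$. By the Markov property, for every interval $J$ of length one,
\begin{equation}
\sum_{l\ge0}\tilde P(S_l\in J)\le\sum_{l\ge0}\tilde P(S_l\le1)\le\frac{e^s}{1-\theta}.
\label{green}
\end{equation}

When $n=d$, write $a=\sum_jc_ja_j$. If $\nu_j$ is a unit normal to the vectors $a_i$ with $i\ne j$, then $c_j=(a\cdot\nu_j)/(a_j\cdot\nu_j)$ has the law of $U/V$. For $u=\Lambda/x$, Eq.~(\ref{cav}) gives
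\begin{equation}
u\le{\bf 1}_{n=d}\sum_{j=1}^dc_j^2u_j+Q,\qquad Q=\Lambda\eta+{\bf 1}_{n>d}\sqrt{\frac{u_{(1)}u_{(2)}}{\sigma\sigma'}},
\label{lin}
\end{equation}
where $u_{(1)},u_{(2)}$ are the two largest inputs. By Eq.~(\ref{sig}) and $u\ge\Lambda\eta$, we have $\langle Q^\gamma\rangle\le C\langle u^{\gamma/2}\rangle^2$ for $0<\gamma<2/3$.

Choose $\alpha$ with $s<2\alpha<\min(2s,2/3)$. Since $d\,P(n=d)=\theta$,
\[
\langle u^\alpha\rangle\le\theta\chi(\alpha)\langle u^\alpha\rangle+C\langle u^{\alpha/2}\rangle^2,\qquad\theta\chi(\alpha)<1 .
\]
Proposition 3 and Eq.~(\ref{RH}) give $\langle u^\alpha\rangle\le C$, and so $\langle Q^{2\alpha}\rangle\le C$.

Let $H(t)=\langle\min(1,tu)\rangle\ge F(t)$. By subadditivity, Eq.~(\ref{lin}) gives
\[
H(t)\le\tilde E\big[e^{-sS_1}H(te^{S_1})\big]+C\min(1,t^{2\alpha}).
\]
Iterate this inequality. The remainder after $l$ steps is at most $\theta^l$. With Eq.~(\ref{green}) we obtain
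\[
H(t)\le Ct^s\sum_{l\ge0}\tilde E\min\big((te^{S_l})^{-s},(te^{S_l})^{2\alpha-s}\big)\le Ct^s .
\]

\textsl{Proof of the second part of Proposition 7}. When $n=d$, let $x_j$ be the smallest input and take $\phi$ parallel to $\nu_j$ in Eq.~(\ref{var}). This gives $x\le(\eta+x_jV^2)/U^2$, with $(U,V)$ independent of the inputs. For any $t_0$ put $t_1=(U/V)^2(t_0-\hat\eta/U^2)$. Then
\[
F(t_0)\ge\frac\theta d\big\langle1-(1-F(t_1))^d\big\rangle\ge\tilde E\big[e^{-sS_1}F(t_1)e^{-CF(t_1)}\big].
\]
The iterates of the map $t_0\mapsto t_1$ are
\[
t_l=e^{S_l}(t_0-\hat\eta W_l),\qquad W_l=\sum_{i\le l}e^{-S_{i-1}}U_i^{-2}.
\]
Hence $Y_l=e^{-sS_l}F(t_l)\exp(-C\sum_{i=1}^lF(t_i))$ is a nonnegative supermartingale under $\tilde P$.

Take $t_0=R\hat\eta$. If $t_0\ge2$ then $F(t_0)\ge1/2$, which suffices. Otherwise let $T$ be the first $l$ with $t_0e^{S_l}\ge2$. The three variables
\[
W_\infty,\qquad t_0e^{S_T},\qquad\sum_{l<T}(t_0e^{S_l})^s
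\]
are tight, uniformly in $t_0<2$. For the first, $\tilde EW_\infty^s\le C/(1-\theta)$. For the second, Eq.~(\ref{green}) bounds the probability of an overshoot larger than $z$ by $C\sum_{i\ge0}\tilde P(S_1>z+i)$, and $S_1$ has an exponential tail. The third has bounded mean by Eq.~(\ref{green}).

For large $R$, all three are at most $R/2$ with probability at least $1/2$. On this event $t_T\ge1$, so $F(t_T)\ge1/2$. Also $e^{-sS_T}\ge\hat\eta^s$, and $\sum_{i\le T}F(t_i)$ is bounded by the first part. Thus $F(t_0)\ge\tilde EY_T\ge c\,\hat\eta^s$. $\square$

\textsl{Proof of Theorem 3}. Let $\mu=\lambda_{\min}(\sum_{j\le k}x_jX_j/\Lambda)$. Since $s<1/2$, Eq.~(\ref{small}) and Proposition 7 give $P(\mu\le t)\le Ct^{2s}$. Therefore
\[
\eta\,m(\eta)\le\langle\min(1,\hat\eta/\mu)\rangle\le C\hat\eta^{2s}.
\]
Conversely, suppose that the root has degree $d+1$ and $x_1,x_2\le R\eta$. Testing with the normal to the other $d-1$ vectors gives $\eta\tr g\ge1/(1+2R)$. By Proposition 7 this event has probability at least $c\,\hat\eta^{2s}$. So $\eta\,m\asymp\hat\eta^{2s}$.

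Since $\langle h\rangle\asymp\Lambda$, the sum rule (\ref{sum}) now reads $\eta\Lambda\asymp\delta+(\eta/\Lambda)^{2s}$. Hence $\eta\Lambda\asymp\delta+\eta^{4s/(1+2s)}$, and
\[
\int\frac{\eta^2\,d\Phi(\omega)}{\eta^2+\omega^2}\asymp\Psi(\eta).
\]
This gives $\Phi(\omega)\le C\Psi(\omega)$ for $\omega\le1$, and the same bound is trivial for $\omega>1$. For $A\ge1$ we have $\Psi(A\eta)\le A^{4s}\Psi(\eta)$, with $4s<2$. Therefore
\[
c\Psi(\eta)\le\Phi(A\eta)+2\eta^2\int_{A\eta}^\infty\frac{\Phi(\omega)}{\omega^3}\,d\omega\le\Phi(A\eta)+CA^{4s-2}\Psi(\eta).
\]
A large fixed $A$ gives the lower bound in Eq.~(\ref{buck}). $\square$

\section{Conclusions}

The Marchenko-Pastur description of the isostatic transition does not require infinite dimension. When all degrees are at least $d+2$, the plateau, the linear law for $\omega_*$ and the square-root edge are exact in every dimension $d\ge2$, and the modes on the plateau are extended. The two amplitudes are tied by $2\pi dD_0\,\omega_*=|Z-2d|$. A positive fraction of vertices of degree $d+1$, however small, changes the critical exponents.

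Some questions remain open. Theorems 2 and 3 concern the integrated density and do not determine the spectral type. The hypostatic phase is treated only near the transition and without vertices of degree $d+1$. Our results do not cover Poisson degrees, or real packings, whose bond directions are correlated.

\appendix

\section{The condition (M)}

For $k=2d$, group the trials of ${\rm Bin}(2d,1-t)$ into $d$ pairs. Then $(d-{\rm Bin})^+$ is at most the number of pairs with no success, which has mean $d\,t^2$. For $d\ge2$ the inequality is strict with positive probability. This proves (\ref{M}). Increasing $k$ lowers its left side and raises its right side, so it holds for all regular graphs with $Z\ge2d$.

The ensembles of \cite{BPPS} have $d=3$ and $k=z_0+{\rm Poisson}(z_1)$, with $z_0\ge4$. For $(z_0,z_1)=(4,2)$ and $u=1-t$, the left side of (\ref{M}) is
\[
t^2e^{-2u}\,(3+6u+3u^2-8u^3+2u^4)<3t^2 .
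\]
A Bernoulli variable is dominated in the convex order by the Poisson variable with the same mean, and $j\mapsto(3-j)^+$ is convex and decreasing. So (\ref{M}) holds whenever $z_0+z_1\ge6$. In all these cases $\theta\le2e^{-2}<1$.

\section{An inequality on arbitrary graphs}

\textsl{Proposition 8}. Take any simple graph with $N$ vertices, average degree $Z$ and maximum degree $\bar k\ge1$, with independent uniform bond vectors in dimension $d\ge2$. Let $m=\eta\langle{\rm Tr}(\eta^2+L)^{-1}\rangle/(Nd)$. For $0<\eta\le1$,
\[
m^2+\frac{Z-2d}{2d\,\eta}\,m\ge\frac{Z^2}{8d^2\,\bar k(\bar k+2)} .
\]

In particular, a limit of isostatic networks of bounded degree cannot have $\Phi(\omega)=o(\omega)$. This applies to the lattice $\mathbb Z^d$ with random bond vectors. It is a rigorous form, for the Stieltjes transform and for independent directions, of the lower bound argued in \cite{WNW}.

\textsl{Proof of Proposition 8}. Let $G=(\eta^2+L)^{-1}$, and for $e=(i,j)$ let $B_e^T\phi=\phi_i-\phi_j$. Put $r_e=\tr B_e^TGB_e$ and $s_e=1-a_e^TB_e^TGB_ea_e$. Then
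\begin{equation}
\sum_er_e\le2\bar k\,{\rm Tr}\,G,\qquad\sum_es_e=\frac N2(Z-2d)+\eta^2\,{\rm Tr}\,G .
\label{rs}
\end{equation}
Let $Q$ be the matrix $B_e^TGB_e$ computed without the edge $e$. It is independent of $a_e$, and $Q\ge1/(\bar k+1)$.

Sample $a_e$ by choosing a uniform two-dimensional plane and then a uniform angle $\varphi$ in it. Let $q_1,q_2$ be the eigenvalues of the compression of $Q$ to the plane. The rank-one formula gives
\[
s_e=\frac1{1+q_1\cos^2\varphi+q_2\sin^2\varphi},\qquad r_e\ge(q_1+q_2+q_1q_2)\,s_e ,
\]
where the right side of the inequality is the trace over the plane. The angular average of $s_e$ is $[(1+q_1)(1+q_2)]^{-1/2}$. Hence
\[
\langle r_e\rangle_\varphi\langle s_e\rangle_\varphi\ge1-\frac1{(1+q_1)(1+q_2)}\ge\frac1{\bar k+2}.
\]
By the Cauchy-Schwarz inequality, $\langle\sum r_e\rangle\langle\sum s_e\rangle\ge(NZ/2)^2/(\bar k+2)$. Now insert Eq.~(\ref{rs}). $\square$

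\end{document}
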